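\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{exs}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mA}{\mathbb{A}}\newcommand{\mO}{\mathbb{O}}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\SL}{\mathfrak{sl}}
\newcommand{\la}{\lambda}\newcommand{\ul}{{\underline{\lambda}}}
\newcommand{\Pol}{\operatorname{Pol}}\newcommand{\HOM}{\operatorname{HOM}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\title{\bf A categorification of tensor products of Weyl modules at roots of unity of prime power order}
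\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We categorify all tensor products of Weyl modules for quantum $\SL_2$ when $q^2$ is a root of unity of prime power order $N$. The same is done for every simply-laced Kac--Moody algebra and, with dual Weyl modules, for every symmetric one. All divided powers act by functors, Lusztig's relations hold between these functors, and the $N$-th powers of the Chevalley functors vanish. We also show that a construction over a symmetric tensor category cannot reach any other order.
\end{abstract}

\tableofcontents

\section*{Introduction}
Extending \cite{BFK}, Frenkel, Khovanov and Stroppel \cite[Theorem 4.1]{FKS} realised the $U_q(\SL_2)$-module
\[ V_{\bf d}=V_{d_1}\otimes\cdots\otimes V_{d_r} \]
as the Grothendieck group of a graded category of Harish-Chandra bimodules. For generic $q$ the subject is now well understood. Webster \cite{We} categorified the integral forms of such tensor products for all symmetrisable Kac--Moody algebras, and Losev and Webster \cite{LW} proved a uniqueness theorem.

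The programme of Crane and Frenkel \cite{CF} needs $q$ to be a root of unity, and here much less is known. One wants a cyclotomic ring as ring of scalars, and one wants the relation $E^N=0$ to come from a vanishing functor. For $N=p$ prime, the $p$-DG algebras of \cite{Kh,Qi1} provide the framework. It was applied to the quantum group in \cite{KQ,EQ1,EQ2}, with a first step for $\SL_3$ in \cite{Ste}, and recently to coloured link homology in \cite{QRSW}. Two families of tensor products have been treated, both for $\SL_2$ and prime $N$: the modules $V_{d_1}\otimes V_{d_2}$ by Khovanov, Qi and Sussan \cite{KQS}, and $V_1^{\otimes r}$ by Qi and Sussan \cite{QS}. The general $V_{\bf d}$ is left as a problem in the introduction of \cite{QS}. For other $N$, the cyclotomic ring itself was categorified in \cite{LQ}.

In this paper we solve this problem, for all prime powers $N$ and beyond $\SL_2$. Let $\mO_N=\mathbb{Z}[q,q^{-1}]/(\Phi_N(q^2))$, where $\Phi_N$ is the cyclotomic polynomial. For any dominant weights $\la_1,\dots,\la_r$ of a simply-laced Kac--Moody algebra we construct a triangulated category $\cC_N$ with
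\[ K_0(\cC_N)\cong\mO_N\otimes(V_{\la_1}\otimes\cdots\otimes V_{\la_r}). \]
The divided powers act by functors $\cE_i^{(a)}$, $\cF_i^{(a)}$, and $\cE_i^N\cong0\cong\cF_i^N$. A second category $\cD_N$ does the same for dual Weyl modules, for every symmetric Cartan matrix. This is Theorem~\ref{main}.

We replace the $p$-differential $y^2\frac{d}{dy}$ of \cite{KQ} by its flow $y\mapsto y/(1-ty)$, and so let a higher Frobenius kernel of the additive group act on Webster's algebras. Divided powers of this differential appear in \cite{EQ3}, and Steenrod operations were used in a similar spirit in \cite{BC}. In Section~\ref{equiv} we lift all of Lusztig's relations to equivariant bimodules. For the first Frobenius kernel, the divided power and commutator relations for $\SL_2$ are due to Elias and Qi \cite{EQ2}, and the lowest Serre relation to Khovanov and Qi \cite{KQ}. The Grothendieck groups are computed in Section~\ref{roots}. We use neither a stratification nor a description of the indecomposable projectives. An upper bound comes from the relations, through a presentation of the integral form proved in Section~\ref{qg}, and a lower bound comes from pairing $\cC_N$ with $\cD_N$.

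Section~\ref{limits} shows that two natural strengthenings are false. The order $N$ must be a prime power if the base category comes from a symmetric tensor category, and $\cC_N$ cannot be replaced by its idempotent completion. For Cartan matrices with an entry below $-1$ we obtain the tensor product of Weyl modules only as a quotient of $K_0(\cC_N)$. Non-symmetric Cartan matrices are not treated.

\section{Quantum groups and their Weyl modules}\label{qg}
\subsection{Definitions and preliminaries}
Fix a quiver without loops, with finite vertex set $I$ and $m_{ij}$ arrows from $i$ to $j$. It defines a Kac--Moody algebra $\mathfrak g$ with $a_{ij}=-m_{ij}-m_{ji}$ for $i\neq j$. We call $\mathfrak g$ \emph{simply-laced} if all these entries are $0$ or $-1$. The value of a weight $\mu$ on the $i$-th simple coroot is written $\mu^i$.

Let $\mA=\mathbb{Z}[q,q^{-1}]$, let $\dot U$ be Lusztig's modified integral form, and let $U$ be the $\mA$-algebra generated by the divided powers $F_i^{(a)}$, with canonical basis $\mathbf B$. In $U$ we have $F_i^{(0)}=1$ and
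\begin{gather}
F_i^{(a)}F_i^{(b)}=\qbin{a+b}{a}F_i^{(a+b)},\label{div}\\
\sum_{s=0}^a(-1)^sq^{\pm s(a-1+a_{ij}b)}F_i^{(a-s)}F_j^{(b)}F_i^{(s)}=0\qquad(i\neq j,\ b\geq1,\ a>-a_{ij}b),\label{serre}
\end{gather}
for either sign \cite[7.1.5]{Lu}. For dominant $\la$ let $V_\la=Uv_\la$ be the Weyl module, that is, the standard $\mA$-lattice in the integrable module of highest weight $\la$. We use the following facts from \cite[14.3--14.5]{Lu}.
\begin{enumerate}[(B1)]
\item The left ideal $\fl_i^n=\sum_{a\geq n}UF_i^{(a)}$ is spanned by a subset of $\mathbf B$. We put $\fl_i=\fl_i^1$.
\item The annihilator of $v_\la$ is $\sum_i\fl_i^{\la^i+1}$. The set $\mathbf B(\la)$ of elements of $\mathbf B$ outside it gives a basis of $V_\la$.
\item In type $A_2$, $\mathbf B$ consists of the $F_i^{(c)}F_j^{(b)}F_i^{(a)}$ with $i\neq j$ and $b\geq a+c$.
\end{enumerate}
For $\ul=(\la_1,\dots,\la_r)$ put $V_\ul=V_{\la_1}\otimes\cdots\otimes V_{\la_r}$, with $E_i$ and $F_i$ acting on two factors by $E_i\otimes1+K_i\otimes E_i$ and $F_i\otimes K_i^{-1}+1\otimes F_i$. If $\ul'$ omits $\la_r$, induction on the height in the last factor gives
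\begin{equation}\label{gen}
V_\ul=U\cdot(V_{\ul'}\otimes v_{\la_r}).
\end{equation}

\subsection{A presentation of the integral form}
\begin{prop}\label{pres}
If $\mathfrak g$ is simply-laced, then \eqref{div} and \eqref{serre}, with any one choice of signs, are defining relations for $U$ over $\mA$.
\end{prop}
\begin{proof}
For $J\subseteq I$ let $U_J$ be the subalgebra generated by the $F_j^{(a)}$ with $j\in J$, and $U_J^+$ its augmentation ideal.

\emph{Step 1: $U$ is free as a right $U_J$-module.} By (B1), $UU_J^+$ is spanned by a subset of $\mathbf B$. Let $X$ be the span of the rest of $\mathbf B$. Multiplication $X\otimes U_J\to U$ is onto by induction on the height. Let $\operatorname{pr}:U\to X$ be the projection along $UU_J^+$, let $\operatorname{pr}_J:U\to U_J$ be the algebra map killing the other generators, and let $\mathsf r$ be the twisted coproduct of \cite[1.2]{Lu}. Then $(\operatorname{pr}\otimes\operatorname{pr}_J)\mathsf r(xu)$ is $x\otimes u$ plus terms whose first factor has smaller height. So multiplication is also injective.

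\emph{Step 2: for $i\neq j$, the left ideal $\fl_i\cap\fl_j$ is generated by the monomials $F_i^{(a)}F_j^{(b)}$ with $b\geq1$, $a>-a_{ij}b$, and those with $i,j$ interchanged.} These lie in $\fl_i\cap\fl_j$ by \eqref{serre}. By Step 1 we may assume $I=\{i,j\}$. The case $a_{ij}=0$ is clear. In type $A_2$ the intersection is spanned by canonical basis elements. An element $F_i^{(c)}F_j^{(b)}F_i^{(a)}$ in (B3) with $b>a\geq1$ is a left multiple of one of our monomials. Up to interchanging $i,j$, the others are the $F_i^{(c)}F_j^{(b)}$ with $c\leq b$. Such an element does not kill $v_{b\omega_j}$, so it is not in $\fl_i$.

\emph{Step 3.} Let $\tilde U$ be the algebra given by the presentation, with left ideals $\tilde\fl_i$. Fix a weight $\nu\neq0$ and assume that $\tilde U\to U$ is bijective in all smaller heights. In weight $\nu$ we then have
\[ \tilde U\otimes_{U_i}U_i^+=U\otimes_{U_i}U_i^+\cong\fl_i \]
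by Step 1. Hence $\tilde\fl_i\to\fl_i$ is bijective in weight $\nu$; call its inverse $\iota_i$. By \eqref{serre}, left multiples in $\tilde U$ of the monomials of Step 2 lie in $\tilde\fl_i\cap\tilde\fl_j$. So $\iota_i=\iota_j$ on $\fl_i\cap\fl_j$. Every $\beta\in\mathbf B$ of weight $\nu$ lies in some $\fl_i$, and $\iota_i(\beta)$ is therefore independent of $i$. These elements span $\tilde U_\nu=\sum_i(\tilde\fl_i)_\nu$ and map to a basis of $U_\nu$.
\end{proof}

\section{Tensor product algebras and their Grothendieck groups}
\subsection{Preliminaries}
Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$. Modules are graded, and $\langle k\rangle$ shifts the grading up by $k$. For sets of variables write $\Delta(Y,Z)=\prod_{y\in Y,z\in Z}(y-z)$.

A \emph{word} is a sequence of black letters $i\in I$ and red letters $\la_1,\dots,\la_r$, the red ones occurring once each and in this order. If $i$ occurs $\nu_i$ times, the word has \emph{content} $\nu=\sum\nu_i\alpha_i$ and \emph{weight} $\mu=\sum\la_k-\nu$. Each black letter carries its own variable, and each red letter carries the constant $0$. We put $m_{i\la}=\la^i$ and $m_{\la i}=0$.

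Let $\Pol$ be the direct sum over all words $w$ of the polynomial rings in the variables of $w$. Let $\tilde T$ be the algebra of operators on $\Pol$ generated by
\begin{itemize}
\item the projections $1_w$, and multiplication by the variables (of degree $2$);
\item the divided differences $\phi\mapsto(\phi(y,z)-\phi(z,y))/(y-z)$ for two adjacent equal black letters (of degree $-2$);
\item the crossings, which turn adjacent different letters $ij$, not both red, into $ji$, keep their variables $y,z$ attached to them, and multiply by $(y-z)^{m_{ij}}$ (of degree $m_{ij}+m_{ji}$).
\end{itemize}
Let $T=T^\ul=\bigoplus_\nu T_\nu$ be the quotient by the ideal generated by the $1_w$ for which $w$ begins with a black letter. For $r=0$ we have $T=\Bbbk$. Appending letters on the right gives non-unital homomorphisms between these algebras.

We also use \emph{thick words}, made of red letters and blocks $i^{(a)}$. For a thick word $w$, let $\Pol_w\subset\Pol$ consist of the polynomials on words \emph{ending} in $w$ which are symmetric in each block of $w$. The nilHecke algebra consists of all operators linear over the symmetric polynomials. Hence $\Pol_w$ is the image of an idempotent $\epsilon_w\in\tilde T$. We identify $\tilde T\epsilon_w$ with the restrictions of operators in $\tilde T$ to $\Pol_w$, and $\epsilon_w\tilde T$ with the operators in $\tilde T$ having image in $\Pol_w$.

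Besides multiplication by polynomials, $\tilde T$ contains the following operations on blocks. \emph{Splitting} a block is an inclusion. \emph{Merging} adjacent blocks $Y,Z$ of one colour sends $\phi$ to the sum of $\phi/\Delta(Y,Z)$ over all ways to divide the union. \emph{Crossing} blocks $Y,Z$ of different colours $i,j$ multiplies by $\Delta(Y,Z)^{m_{ij}}$.

\subsection{The categorification for generic $q$}
Let $\cF_i^{(a)}$, $\cE_i^{(a)}$ and $\cI=\cI_{\la_r}$ be given by the bimodules $T\epsilon_{i^{(a)}}$, $\epsilon_{i^{(a)}}T$ and $T\epsilon_{\la_r}$, with the usual grading shifts. The last one takes $T^{\ul'}$-modules to $T^\ul$-modules. We use the following results of Webster \cite[Theorem B and Chapter 4]{We}.
\begin{enumerate}[(W1)]
\item $\tilde T$ is Webster's diagram algebra, whose polynomial representation is faithful. It has a basis consisting of one reduced diagram for each permutation of letters that keeps the red ones in order, multiplied by monomials. Each $T_\nu$ is finite dimensional.
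\item The functors $\cE_i^{(a)}$, $\cF_i^{(a)}$ are exact, preserve projectives, are biadjoint up to shift, and are part of an action of the Kac--Moody $2$-category.
\item The Grothendieck group of finitely generated projective $T$-modules is $V_\ul$. The three functors induce $F_i^{(a)}$, $E_i^{(a)}$ and $v\mapsto v\otimes v_{\la_r}$.
\end{enumerate}
The Euler form $\dim_q\HOM_T(P,M)$ pairs projective and finite dimensional modules perfectly. So the Grothendieck group of finite dimensional modules is the contragredient module $V_\ul^\vee$. It is the tensor product of the dual Weyl modules \cite[Chapter 5]{We}.

\subsection{The Sto\v si\'c formula}\label{stosic}
Let $W(k,n)$ be the space of symmetric polynomials in $k$ variables of degree at most $n-k$ in each. We centre its grading, so that $\dim_qW(k,n)=\qbin nk$ for $n\geq0$.

Fix a colour $i$, which we omit, and integers $0\leq k\leq\min(a,b)$. Let $Y$ be a set of $a+b-k$ adjacent variables, and write $\bar A=Y\setminus A$. A polynomial symmetric in two blocks $A,\bar A$ is regarded as a function $\phi(A)$ of the subset $A$. For $\pi$ symmetric in $k$ variables, define an operator from the case $|A|=a$ to the case $|B|=b$ by
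\begin{equation}\label{theta}
(\theta_{k,\pi}\phi)(B)=\sum_{D\subseteq B,\ |D|=k}\frac{\pi(D)}{\Delta(B\setminus D,D)}\sum_{A\supseteq D}\frac{\phi(A)}{\Delta(\bar A,A\setminus D)} .
\end{equation}
Here $A$ and $B$ are the right-hand blocks. In diagrams, a strand $D$ of thickness $k$ labelled by $\pi$ is split off $A$ and merged into $B$, while the two other strands cross. Let $\theta'_{k,\pi}$ be the mirror image. It is given by the same formula with $(A,a)$ and $(B,b)$ interchanged, and with $A,B$ as left-hand blocks.

On modules of weight $\mu$, put $n=\mu^i-a+b$ and consider the bimodule maps
\begin{align*}
\rho_k&:W(k,n)\otimes\cF^{(a-k)}\cE^{(b-k)}\to\cE^{(b)}\cF^{(a)},&\pi\otimes x\otimes x'&\mapsto x\,\theta_{k,\pi}\,x',\\
\rho'_k&:\cF^{(a)}\cE^{(b)}\to W(k,-n)^*\otimes\cE^{(b-k)}\cF^{(a-k)},&x\otimes x'&\mapsto(\pi\mapsto x\,\theta'_{k,\pi}\,x').
\end{align*}
The Sto\v si\'c decomposition \cite[Section 5]{KLMS} holds over $\mathbb Z$, as do its images under the symmetries of the $2$-category. Through (W2) they give:
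\begin{enumerate}[(W4)]
\item If $n\geq0$, the sum of the $\rho_k$ is an isomorphism. If $n\leq0$, the map with components $\rho'_k$ is an isomorphism.
\end{enumerate}

\section{The equivariant version and the action of $\dot U$}\label{equiv}
\subsection{Equivariant lifts of algebras and functors}
Let $H_\infty$ be the Hopf algebra of distributions on the additive group, with basis $\partial^{(n)}$ of degree $2n$. An action is described by the series $g=g_t=\sum\partial^{(n)}t^n$. It satisfies $g_0=1$ and $g_tg_{t'}=g_{t+t'}$, and acts diagonally on tensor products. For a set $Y$ of variables put
\[ \sigma(y)=\frac{y}{1-ty},\qquad u_Y=\prod_{y\in Y}(1-ty). \]
Then $\sigma=\sigma_t$ is an action on $\Pol$ by ring automorphisms, and
\begin{equation}\label{sig}
\sigma\,\Delta(Y,Z)=u_Y^{-|Z|}u_Z^{-|Y|}\Delta(Y,Z).
\end{equation}
Since $(1-t'y)\sigma_{t'}(1-ty)=1-(t+t')y$, the operator $u_Y^c\sigma$ is again an action for every $c\in\mathbb Z$. From $u_y^c\sigma(y^e)=y^e(1-ty)^{c-e}$ we see that it preserves the condition of having degree at most $c$ in $y\in Y$. In particular $W(k,n)$ is an $H_\infty$-module via $u_Y^{n-k}\sigma$.

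For an operator $x$ write $\sigma(x)=\sigma x\sigma^{-1}$. This fixes $1_w$, multiplies a divided difference by $u_yu_z$, and multiplies a crossing by $(u_yu_z)^{-m_{ij}}$. So $\tilde T$ and $T$ are $H_\infty$-module algebras, compatibly with appending letters.

For a word of content $\nu$ and weight $\mu$, define
\[ e_i=-\nu_i+\sum_jm_{ij},\qquad f_i=-\nu_i+\sum_jm_{ji},\qquad\text{so that}\quad e_i+f_i=\mu^i, \]
where $j$ runs over all letters of the word, black and red. We make the bimodules of $\cF_i^{(a)}$, $\cE_i^{(a)}$ and $\cI$ equivariant by
\begin{equation}\label{twist}
g(x)=\sigma(x)\,u_A^{f_i},\qquad g(x)=u_A^{e_i}\,\sigma(x),\qquad g(x)=\sigma(x)
\end{equation}
respectively. Here $A$ is the block $i^{(a)}$, and $e_i,f_i$ are always evaluated in the source of the functor. The formulas make sense for $\tilde T$ because $\sigma$ and $u_A$ preserve $\Pol_{i^{(a)}}$, and they pass to $T$.

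A composite of functors $\cF$ and $\cI$ has a bimodule $T\epsilon_w$. Let $P_w$ be $\Pol_w$ with the action $\big(\prod u_A^{-f}\big)\sigma$, the product running over the blocks of $w$ with their exponents from \eqref{twist}. Then \eqref{twist} is the conjugation action on operators $P_w\to\Pol$. So an equivariant operator $P_w\to P_{w'}$ in $\tilde T$, involving only these final letters, gives an equivariant bimodule map $T\epsilon_{w'}\to T\epsilon_w$. Likewise a composite of functors $\cE$ has a bimodule $\epsilon_wT$, and is governed covariantly by $\Pol_w$ with the action $\big(\prod u_A^{e}\big)\sigma$.

\subsection{A functorial action of $\dot U$}
Let $\cG$ stand either for $\cF_j^{(b)}$ with $j\neq i$, or for $\cI$. In the second case $j$ is the red letter and $b=1$. Put $m=b(m_{ij}+m_{ji})$.

\begin{theorem}\label{rel}
The following hold for equivariant bimodules.
\begin{enumerate}[(a)]
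\item There are isomorphisms
\[ \cF_i^{(b)}\cF_i^{(a)}\cong W(b,a+b)^*\otimes\cF_i^{(a+b)},\qquad\cE_i^{(a)}\cE_i^{(b)}\cong W(a,a+b)\otimes\cE_i^{(a+b)}. \]
\item $\cG\cE_i^{(a)}\cong\cE_i^{(a)}\cG$.
\item For $a>m$ there is an exact sequence, with maps of degree $a-1-m$,
\[ 0\to\cF_i^{(a)}\cG\to\cF_i^{(a-1)}\cG\cF_i\to\cdots\to\cG\cF_i^{(a)}\to0. \]
For black $j$ there is also such a sequence for the functors $\cE$.
\item On weight $\mu$, put $n=\mu^i-a+b$. If $n\geq0$, then $\cE_i^{(b)}\cF_i^{(a)}$ has a filtration with subquotients $W(k,n)\otimes\cF_i^{(a-k)}\cE_i^{(b-k)}$. If $n\leq0$, then $\cF_i^{(a)}\cE_i^{(b)}$ has a filtration with subquotients $W(k,-n)^*\otimes\cE_i^{(b-k)}\cF_i^{(a-k)}$. In both cases $0\leq k\leq\min(a,b)$.
\end{enumerate}
The sequences and filtrations split after forgetting the $H_\infty$-action.
\end{theorem}

For $\SL_3$, the non-equivariant complexes in (c) are due to Sto\v si\'c \cite{St}.

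\begin{proof}[Proof of (a), (b) and (c)]
(a) Let $A,B$ be the blocks of $i^{(a)}i^{(b)}$. Adding $A$ lowers $f_i$ by $a$, so the action on $P_{i^{(a)}i^{(b)}}$ is $u_{A\cup B}^{-f_i}u_B^a\sigma$. Hence multiplication
\[ W(b,a+b)\otimes P_{i^{(a+b)}}\to P_{i^{(a)}i^{(b)}}, \]
with the first factor evaluated on $B$, is equivariant. It is bijective, because the Schur polynomials in $B$ that fit in a $b\times a$ box form a basis over the symmetric polynomials in $A\cup B$. Its components and those of its inverse lie in the nilHecke algebra. This gives the first isomorphism. For the second, removing $B$ raises $e_i$ by $b$. The action is then $u_{A\cup B}^{e_i}u_A^b\sigma$, and the same argument applies.

(b) Let $\chi$ be the crossing from $i^{(a)}j^{(b)}$ to $j^{(b)}i^{(a)}$, with blocks $A$ and $Z$. The map $x\otimes x'\mapsto x\chi x'$ is onto by the basis in (W1), and both sides have the same dimension by (W3). By \eqref{sig}, $\sigma(\chi)=u_A^{-bm_{ij}}u_Z^{-am_{ij}}\chi$. Adding $Z$ raises $e_i$ by $bm_{ij}$, and removing $A$ lowers $f_j$ by $am_{ij}$. So the map is equivariant.

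(c) Let $P_s=P_w$ for $w=i^{(s)}j^{(b)}i^{(a-s)}$. Let $Y$ be the set of its $a$ variables of colour $i$, and $Z$ the middle block. Write elements as functions $\phi(K)$ of the last block $K\subseteq Y$. Up to a factor $u_Y^cu_Z^{c'}$, which is independent of $s$ and commutes with the operators below, the action on $P_s$ is
\begin{equation}\label{gs}
(g\phi)(K)=u_K^{s-bm_{ji}}u_Z^{-sm_{ij}}\sigma(\phi(K)).
\end{equation}
Put $\xi(y)=y^{a-1-m}\Delta(y,Z)^{m_{ij}}$ and $\eta(y)=\Delta(y,Z)^{m_{ji}}$. Define $d:P_{s+1}\to P_s$ and $h:P_{s-1}\to P_s$ by
\[ (d\phi)(K)=\sum_{y\in K}\frac{\xi(y)\,\phi(K\setminus y)}{\Delta(y,K\setminus y)},\qquad(h\phi)(K)=\sum_{y\in Y\setminus K}\frac{\eta(y)\,\phi(K\cup y)}{\Delta(y,Y\setminus(K\cup y))}. \]
Up to sign, each splits off one strand, crosses it over $Z$, multiplies by a power of $y$, and merges it. So $d,h\in\tilde T$.

In $d^2$ the terms for $(y,y')$ and $(y',y)$ cancel. In $dh+hd$ the terms that exchange $y\in K$ with $y'\notin K$ cancel as well, since they contain the factors $(y-y')^{-1}$ and $(y'-y)^{-1}$ respectively. What remains is multiplication by
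\[ \sum_{y\in Y}\frac{\xi(y)\eta(y)}{\Delta(y,Y\setminus y)}=1, \]
by Lagrange interpolation, as $\xi\eta$ is monic of degree $a-1$. So the complex is contractible.

For $|K|=a-s$, formula \eqref{sig} shows that $\sigma$ multiplies $\xi(y)/\Delta(y,K\setminus y)$ by $u_y^{-s+bm_{ji}}u_{K\setminus y}u_Z^{-m_{ij}}$. With \eqref{gs} this gives $gd=dg$.

In the normalisation (W3), splitting or merging blocks of sizes $c,c'$ has degree $-cc'$. So $d$ has degree $-(a-1)+m+2(a-1-m)=a-1-m$.

For the functors $\cE$, take $K$ to be the first block, of size $a-s$. The action is then \eqref{gs} with $m_{ij}$ and $m_{ji}$ interchanged, and the mirror image of the argument applies.
\end{proof}

\subsection{The commutator relation}
We return to the notation of Section~\ref{stosic} and fix $n\geq0$. Let $\theta$ be an operator with the same source and target as $\theta_{k,\pi}$, linear over the symmetric polynomials in $Y$. Merging is a Frobenius trace, so
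\[ (\theta\phi)(B)=\sum_A\theta(B,A)\phi(A),\qquad\theta(B,A)=\frac{\kappa(B,A)}{\Delta(\bar A,A)}, \]
for a unique \emph{kernel} $\kappa$ that is a sum of products $\phi_1(B)\phi_2(A)$ of polynomials. Put
\[ G=A\cap B,\qquad C=\bar A\cap\bar B. \]
We call $|C|=|G|-k$ the \emph{level} of $(B,A)$. The pairs of a given level form one orbit of the symmetric group. Note that $u_A/u_{\bar B}=u_B/u_{\bar A}=u_G/u_C$. Let $\theta^g$ be the series of operators with kernel
\begin{equation}\label{kg}
(u_G/u_C)^{n-k}\,\sigma(\kappa).
\end{equation}

\begin{lemma}\label{key}
For $\pi\in W(k,n)$, each coefficient of $\theta_{k,\pi}^g-\theta_{k,g\pi}$ is a sum of composites $x_1\theta_{k+l,\pi'}x_2$ with $l\geq1$ and $\pi'\in W(k+l,n)$. Here $x_2$ splits $l$ variables off $\bar A$, and $x_1$ merges them into $\bar B$. Both may include multiplication by a polynomial, and neither involves the blocks $A,B$.
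\end{lemma}
\begin{proof}
Call $\theta$ \emph{regular} if every $\kappa(B,A)$ has degree at most $n-k$ in each variable of $G$. Since $|\bar A|=b-k$, this means that the rational function $\theta(B,A)$ has degree at most $n-b$ in each such variable.

In the summand of \eqref{theta} indexed by $D$, a variable in $D$ occurs with degree at most $(n-k)-(b-k)$, and a variable in $G\setminus D$ occurs with degree $-b$. So $\theta_{k,\pi}$ is regular. At level $0$ only $D=G$ contributes, and the kernel is $\pi(G)$. By \eqref{kg}, the coefficients of $\theta^g_{k,\pi}-\theta_{k,g\pi}$ are therefore regular and vanish at level $0$.

Let $\theta$ be regular and vanish at all levels below some $l\geq1$. Take a pair of level $l$, and $c\in C$, $y\in G$. Replacing $y$ by $c$ in $A$ gives a pair of level $l-1$, and does not change $\kappa$ modulo $c-y$. Hence $\Delta(C,G)$ divides $\kappa(B,A)$. The quotient is symmetric in each of $C$, $G$, $A\setminus B$, $B\setminus A$, and has degree at most $n-k-l$ in each variable of $G$. So at level $l$ the kernel is a sum of terms
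\begin{equation}\label{lead}
\Delta(C,G)\,\gamma_1(C,A\setminus B)\,\gamma_2(C,B\setminus A)\,\pi'(G),\qquad\pi'\in W(k+l,n).
\end{equation}
The composite $x_1\theta_{k+l,\pi'}x_2$ with polynomials $\gamma_1,\gamma_2$ has matrix entries
\[ \sum_{C'\subseteq C,\ |C'|=l}\frac{\gamma_1(C',\bar B\setminus C')\,\gamma_2(C',\bar A\setminus C')}{\Delta(C',\bar B\setminus C')}\;\theta_{k+l,\pi'}(B,A), \]
where the last factor is formed in $Y\setminus C'$. The fraction involves no variable of $G$, so the composite is regular. It vanishes below level $l$. At level $l$ the last factor is $\pi'(G)/\Delta(B\setminus A,A)$, so the kernel is \eqref{lead}. We subtract these composites from $\theta$ and continue with level $l+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rel}(d)]
Write $e,f$ for $e_i,f_i$ in weight $\mu$, so that $e+f=n+a-b$.

Let $n\geq0$. On the source of $\rho_k$ we have $g(x)=\sigma(x)u_{\bar B}^{f+b-k}$ and $g(x')=u_{\bar A}^e\sigma(x')$. On the target, $g$ is $u_B^{e-a}\sigma(\,\cdot\,)u_A^f$. Thus $g(x\theta x')=g(x)\,\theta^\sharp\,g(x')$, where
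\[ \theta^\sharp=u_{\bar B}^{-f-b+k}u_B^{e-a}\,\sigma(\theta)\,u_A^fu_{\bar A}^{-e}. \]
By \eqref{sig} its kernel is $(u_B/u_{\bar A})^{e-a}(u_A/u_{\bar B})^{f+b-k}\sigma(\kappa)$, so $\theta^\sharp=\theta^g$. In Lemma~\ref{key}, $x_1$ and $x_2$ can be absorbed into $x$ and $x'$. So $\rho_k$ commutes with $g$ modulo the images of the $\rho_{k'}$ with $k'>k$. The sub-bimodules $\sum_{k'\geq k}\operatorname{im}\rho_{k'}$ are therefore stable, and (W4) identifies the subquotients.

Let $n\leq0$. On the source of $\rho'_k$ we have $g(x)=\sigma(x)u_A^{f+b}$ and $g(x')=u_B^e\sigma(x')$. On $\cE^{(b-k)}\cF^{(a-k)}$, $g$ is $u_{\bar A}^{e-a+k}\sigma(\,\cdot\,)u_{\bar B}^f$. Now $g(x\theta'x')=g(x)\,\theta^\sharp\,g(x')$ with
\[ \theta^\sharp=u_{\bar A}^{e-a+k}u_A^{-f-b}\,\sigma(\theta')\,u_B^{-e}u_{\bar B}^f . \]
Its kernel is $(u_{\bar A}/u_B)^{e-a+k}(u_{\bar B}/u_A)^{f+b}\sigma(\kappa)=(u_G/u_C)^{-n-k}\sigma(\kappa)$. So the mirror image of Lemma~\ref{key} applies, with $-n$ in place of $n$. This time $x_1$ commutes with $x$, and $x_2$ with $x'$. The error terms therefore vanish on $Z_{k+1}=\bigcap_{k'>k}\ker\rho'_{k'}$. If $Z_{k+1}$ is stable, it follows that $\rho'_k$ is equivariant on it, and so $Z_k$ is stable. Descending induction on $k$ and (W4) finish the proof.
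\end{proof}

\section{Roots of unity}\label{roots}
\subsection{The categories}
Let $N>1$ be a power of $p$. The $\partial^{(n)}$ with $n<N$ span a Hopf subalgebra $H\subset H_\infty$. As an algebra,
\[ H=\Bbbk[\partial^{(1)},\partial^{(p)},\dots,\partial^{(N/p)}]/(p\text{-th powers of the generators}). \]
Let $H'$ be the subalgebra generated by $\partial^{(N/p)}$, and let $S$ be the quotient of $H$ by the other generators. Then $S$ is free of rank one over $H'$, is self-dual up to shift, and has graded dimension $\Phi:=\Phi_N(q^2)$. The module $H$ is filtered by shifts of $S$. Every finite dimensional $H$-module is filtered by shifts of $\Bbbk$. In $W(1,N)$ we have $g(1)=(1-ty)^{N-1}=\sum_{n<N}t^ny^n$. Hence
\begin{equation}\label{free}
W(1,N)\cong H\cong W(1,N)^*\quad\text{up to shifts.}
\end{equation}

Let $\cM$ be the category of finite dimensional graded $H$-equivariant $T$-modules. Let $\cP\subset\cM$ be the exact subcategory of those that are projective over $T$. Form the Verdier quotients
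\[ \cD_N=D^b(\cM)/\langle S\otimes M\mid M\in\cM\rangle,\qquad\cP_N=D^b(\cP)/\langle S\otimes P\mid P\in\cP\rangle, \]
where the brackets denote the thick subcategory generated. For $T=\Bbbk$ both are the same symmetric monoidal category $\cO_N$.

A \emph{cell} is a shift of a module obtained from the $T^\emptyset$-module $\Bbbk$ by applying $\cI_{\la_1},\dots,\cI_{\la_r}$ in this order, interspersed with any functors $\cF_i^{(a)}$. Let $\cC_N\subset\cP_N$ be the strictly full triangulated subcategory generated by the cells. By \eqref{gen} and (W3), the classes of the cells span $V_\ul$.

\begin{remark}\label{pdg}
{\rm For $N=p$ we have $S=H$, and $T$ is a $p$-DG algebra with $\partial y=y^2$. By Rickard's theorem \cite{Ri} in its form for Frobenius categories, $\cP_p$ is the stable category of $\cP$. This is the homotopy category of $p$-DG modules that are finitely generated and projective over $T$. In particular $\cO_p$ is the category of $p$-complexes from \cite{Kh}. Let $\dot T$ be the $p$-DG endomorphism algebra of the sum of the unshifted cells of a given content. Then the corresponding summand of $\cC_p$ is the category of finite cell modules over $\dot T$. Its idempotent completion is the compact derived category of $\dot T$ \cite[Corollary 7.15]{Qi1}.}
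\end{remark}

\begin{lemma}\label{simple}
Forgetting the $H$-action gives $K_0(\cM)\cong V_\ul^\vee$.
\end{lemma}
\begin{proof}
On the finite dimensional algebra $T_\nu$, the series $g_t$ is a polynomial in $t$. Its values at $t\in\Bbbk$ are automorphisms, so they preserve the radical $R$. As $\Bbbk$ is infinite, all $\partial^{(n)}$ preserve $R$. Now $T_\nu/R=\prod_L\operatorname{End}_\Bbbk(L)$, where $L$ runs over the graded simple modules up to shift. The centre is stable and lies in degree $0$, so each factor is stable. A rank one element of maximal degree in $\operatorname{End}_\Bbbk(L)$ is invariant. The left ideal it generates is a shift of $L$, and so $L$ has an equivariant lift.

If $M\in\cM$ is simple, then $RM=0$, and $M=\bigoplus_LL\otimes\HOM_T(L,M)$ equivariantly. Simple $H$-modules are shifts of $\Bbbk$, so $M$ is a shift of some $L$.
\end{proof}

\begin{lemma}\label{pair}
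The Euler form induces a pairing $K_0(\cP_N)\times K_0(\cD_N)\to\mO_N$.
\end{lemma}
\begin{proof}
The bifunctor $\HOM_T$ from $\cP\times\cM$ to $H$-modules is exact in both variables. If one argument is tensored with $S$, the result is tensored with $S^*$ or $S$, and is then free over $H'$. Perfect complexes over $H'$ form a thick subcategory. So the $\HOM$ complex is perfect over $H'$ whenever one argument lies in the thick subcategory that we divided by. Since $H'$ is graded local, the Euler characteristic of a perfect complex is divisible by $\dim_qH'=\Phi$.
\end{proof}

\subsection{The categorification theorem}
\begin{theorem}[Categorification Theorem]\label{main}
Let $\mathfrak g$ be a symmetric Kac--Moody algebra, $\ul$ any sequence of dominant weights, and $N>1$ a power of $p$.
\begin{enumerate}[(a)]
\item $K_0(\cO_N)\cong\mO_N$. The categories $\cC_N$ and $\cD_N$ are module categories over $\cO_N$. The $\cE_i^{(a)}$ and $\cF_i^{(a)}$ act on both by triangulated functors, which commute with $\cO_N$ and satisfy the relations of Theorem~\ref{rel}. Moreover
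\[ \cE_i^N\cong0\cong\cF_i^N. \]
\item There is an isomorphism of $\dot U$-modules $K_0(\cD_N)\cong\mO_N\otimes_\mA V_\ul^\vee$.
\item There is a surjection $K_0(\cC_N)\to\mO_N\otimes_\mA V_\ul$ which intertwines all divided powers. Its kernel consists of the classes orthogonal to $K_0(\cD_N)$.
\item If $\mathfrak g$ is simply-laced, this surjection is an isomorphism. In particular, for $\mathfrak g=\SL_2$ and every ${\bf d}$,
\[ K_0(\cC_N)\cong\mO_N\otimes_\mA(V_{d_1}\otimes\cdots\otimes V_{d_r}). \]
\end{enumerate}
\end{theorem}

\begin{exs}
{\rm Let $\mathfrak g=\SL_2$, $p=2$, $N=4$ and ${\bf d}=(2,2,2)$. Then $\mO_4=\mathbb Z[q]/(1+q^4)$. The group $K_0(\cC_4)$ is free on the $27$ cells $\cF^{(a_3)}\cI\cF^{(a_2)}\cI\cF^{(a_1)}\cI\,\Bbbk$ with $0\leq a_j\leq2$. The module $W(1,2)$ is acyclic as a $2$-complex, but it is non-zero in $\cO_4$. The functors $\cF^2$ and $\cF^3$ are non-zero. We have $\cF^4\cong0$, although $\cF^{(4)}$ is non-zero.}
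\end{exs}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) The first claim is (b) for $r=0$. By (W2) the functors are exact and preserve $\cP$. They commute with tensoring by $H$-modules, because $H$ is cocommutative. So they descend to $\cD_N$ and $\cP_N$, as does the action of $\cO_N$. In the same way $\cI$ gives a functor between the categories $\cP_N$ for $\ul'$ and $\ul$. The sequences and filtrations of Theorem~\ref{rel} split as bimodules, so they stay exact when applied to any module. By Theorem~\ref{rel}(a),
\[ \cE_i^N\cong W(1,2)\otimes\cdots\otimes W(1,N)\otimes\cE_i^{(N)}, \]
and similarly for $\cF_i^N$ with dual spaces. These functors vanish by \eqref{free}, since $H$ is filtered by shifts of $S$.

Clearly $\cC_N$ is preserved by $\cI$, by the $\cF_i^{(a)}$, and by tensoring with $H$-modules. We show that $\cE_i^{(b)}P\in\cC_N$ for every cell $P$ and every $b$. We use induction on the number of functors that build $P$, the case $P=\Bbbk$ being trivial. If $P=\cG P'$, apply Theorem~\ref{rel}(b). If $P=\cF_i^{(a)}P'$ and $n\geq0$, apply Theorem~\ref{rel}(d). If $n<0$, the object $\cF_i^{(a)}\cE_i^{(b)}P'$ lies in $\cC_N$. By Theorem~\ref{rel}(d) it is filtered by one copy of $\cE_i^{(b)}P$ and by the objects $W(k,-n)^*\otimes\cE_i^{(b-k)}\cF_i^{(a-k)}P'$ with $k\geq1$. A second induction, on $b$, completes the argument.

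(b) Since $[S\otimes M]=\Phi[M]$, Lemma~\ref{simple} gives a surjection $\mO_N\otimes V_\ul^\vee\to K_0(\cD_N)$, compatible with the functors. By Lemma~\ref{pair}, an element of its kernel is orthogonal to all cells. The cells span $V_\ul$, and the pairing of $V_\ul$ with $V_\ul^\vee$ is perfect. So the kernel is zero.

(c) By (b) and Lemma~\ref{pair}, pairing with $K_0(\cD_N)$ defines a map $K_0(\cC_N)\to\mO_N\otimes V_\ul$ with the stated kernel. It sends an object of $\cP$ to the class of its underlying projective module. So it intertwines the divided powers, and it is onto because the cells span $V_\ul$.

(d) Put $K_\ul=K_0(\cC_N)$. This is an $\mO_N$-module generated by the cells. By Theorem~\ref{rel}(a) and (c), the operators $F_i^{(a)}$ on $K_\ul$ satisfy \eqref{div} and \eqref{serre}. By Proposition~\ref{pres}, $K_\ul$ is therefore a $U$-module, and $K_\ul=U\cdot\cI(K_{\ul'})$.

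Write $\la=\la_r$. Theorem~\ref{rel}(c) with $\cG=\cI$ gives
\[ F_i^{(a)}\cI(K_{\ul'})\subseteq\sum_{s\geq1}F_i^{(a-s)}\cI(K_{\ul'})\qquad\text{for }a>\la^i. \]
Let $\beta\in\mathbf B\setminus\mathbf B(\la)$. By (B2), $\beta\,\cI(K_{\ul'})$ is then contained in a sum of spaces $x\,\cI(K_{\ul'})$, with $x\in U$ of smaller height than $\beta$. Induction on the height gives
\[ K_\ul=\sum_{\beta\in\mathbf B(\la)}\beta\,\cI(K_{\ul'}). \]
For $r=0$ the module $K_\emptyset$ is cyclic. By induction on $r$, each weight space of $K_\ul$ is generated by as many elements as the rank of the corresponding weight space of $V_\ul$. By (c) it maps onto a free $\mO_N$-module of that rank, so the map is bijective.
\end{proof}

\subsection{Categorification dictionary}
\begin{center}
\begin{tabular}{|c|c|}\hline
{\bf Quantum group at a root of unity}&{\bf Categories and functors}\\\hline
the ring $\mO_N$&$\cO_N$\\
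quantum binomial coefficients&the $H$-modules $W(k,n)$\\
$[N]=0$&$W(1,N)$ is free over $H$\\
tensor product of Weyl modules&$\cC_N$\\
tensor product of dual Weyl modules&$\cD_N$\\
$v\mapsto v\otimes v_\la$&$\cI_\la$\\
higher Serre relations&the complexes with differential $d$\\\hline
\end{tabular}
\end{center}

\section{The limits of the construction}\label{limits}
\subsection{Other orders}
A dimension argument shows that prime powers are the full range for base categories of this kind. It applies to the stable category of graded modules over any finite dimensional cocommutative Hopf algebra or superalgebra, and to its quotients by thick tensor ideals.

\begin{prop}
Let $\mathcal R$ be an abelian rigid symmetric tensor category over a field $\mathbb F=\operatorname{End}(\mathbf1)$. Let $Q$ be an invertible object, and $\mathcal J$ a proper thick tensor ideal of $D^b(\mathcal R)$. If $N>1$ and $\Phi_N([Q]^2)=0$ in $K_0(D^b(\mathcal R)/\mathcal J)$, then $N$ is a power of the characteristic of $\mathbb F$.
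\end{prop}
\begin{proof}
The categorical dimension is a ring homomorphism $K_0(D^b(\mathcal R))\to\mathbb F$. If $X\in\mathcal J$ had non-zero dimension, then $\mathbf1$ would be a summand of $X\otimes X^*$, and $\mathcal J$ would not be proper. So the homomorphism factors through the Grothendieck ring of the quotient. We have $(\dim Q)^2=\dim Q\dim Q^*=1$, hence $\Phi_N(1)=0$ in $\mathbb F$. Finally $\Phi_N(1)=\ell$ if $N$ is a power of a prime $\ell$, and $\Phi_N(1)=1$ otherwise.
\end{proof}

\subsection{Idempotent completion}
Results of this kind are usually stated for the compact derived category. The theorem identifying compact modules with finite cell modules over positive $p$-DG algebras \cite[Theorem 2.17]{EQ1} was recently corrected by Qi \cite[Remark 5.7]{Qi2}. The distinction already matters for the module $V_2$.

\begin{prop}
Let $\mathfrak g=\SL_2$, ${\bf d}=(2)$ and $N=p\geq5$. The Grothendieck group of the idempotent completion of $\cC_p$ is not finitely generated. In particular it is not $\mO_p\otimes V_2$.
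\end{prop}
\begin{proof}
In weight $0$ we have $T=\Bbbk[y]/(y^2)$ with zero differential, and the cells are the shifts of $T$. Equivariant modules are modules over $\Lambda=T[\partial]/(\partial^p)$. For $c\in\Bbbk$ put $A_c=\Lambda/(\partial-cy)\in\cP$.

The module $M=\Lambda/(\partial^2)$ is an extension of two cells. Since $\partial^2=(\partial-cy)(\partial+cy)$, the complex
\[ M\langle2\rangle\xrightarrow{\ \partial-cy\ }M \]
has cokernel $A_c$ and kernel $A_c\langle4\rangle$. The free resolution of $A_c$ begins $\Lambda\langle2p\rangle\to\Lambda\langle2\rangle\to\Lambda$, and $A_c\langle4\rangle$ lives in degrees $4$ and $6$. So $\operatorname{Ext}^2(A_c,A_c\langle4\rangle)=0$, and the complex is the sum of its shifted cohomologies. Thus $A_c$ is a summand of an object of $\cC_p$.

By Remark~\ref{pdg}, $\cP_p$ is the stable category of a Krull--Schmidt category. It is therefore idempotent complete and contains the completion of $\cC_p$. The trace of the $T$-linear map $\partial$ lies in $\Bbbk y$. It is additive on $\cP$ and vanishes on projective $\Lambda$-modules, so it defines a homomorphism $K_0(\cP_p)\to\Bbbk y$. This sends $[A_c]$ to $cy$. The Grothendieck group of the completion therefore maps onto the additive group of $\Bbbk$, which is not finitely generated.
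\end{proof}

\subsection{Open problems}
The simply-laced hypothesis enters only in Step 2 of Proposition~\ref{pres}. To remove it, it would suffice to show that the operators $F_i^{(a)}$ on $K_0(\cC_N)$ satisfy all integral relations in rank two; we do not know whether they do. For non-symmetric Cartan matrices the variables have different degrees, and the substitution $\sigma$ is not available. Orders $N$ with two distinct prime factors would need a base category of a different kind, such as the one in \cite{LQ}.

\end{document}
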